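\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{mathrsfs}
\usepackage[colorlinks, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\fin}{fin}
\newcommand{\OD}{\mathrm{OD}}

\title{A note on bases over a fixed field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a field $F$, let $\mathsf{B}(F)$ be the statement that every vector space over $F$ has a basis.
We prove in $\mathsf{ZF}$ that, for each single field $F$, $\mathsf{B}(F)$ is equivalent to the axiom of choice.
More generally, the axiom of choice holds if there is a nonzero ring over which every module is a direct summand of a free module.
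This settles the fixed-field problem arising from [A.~Blass, \emph{Contemp. Math.} 31, 31--33 (1984)],
where the axiom of choice is derived from the existence of bases over all fields.
\end{abstract}

\maketitle

\section{Introduction}
In 1905, Hamel~\cite{Hamel1905} used a well-ordering of $\mathbb{R}$ to construct a basis of $\mathbb{R}$ over $\mathbb{Q}$.
His argument shows that the axiom of choice provides a basis for every vector space.
L\"auchli~\cite{Lauchli1962} constructed a permutation model containing a vector space with no basis.
In 1984, Blass~\cite{Blass1984} proved in $\mathsf{ZF}$ that if every vector space over every field has a basis, then the axiom of choice holds.

Blass's argument changes the field with the problem. To select finite subsets from a family of sets,
it uses a field of rational functions whose indeterminates are the elements of those sets.
It therefore does not apply when the scalars are prescribed in advance, as they are in the following statements.
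All rings below have an identity, and all modules are unital left modules.

\begin{definition}
Let $R$ be a nonzero ring.
\begin{enumerate}
  \item $\mathsf{B}(R)$ states that every $R$-module is free, that is, has a basis.
  \item $\mathsf{DS}(R)$ states that every $R$-module is a direct summand of a free $R$-module.
\end{enumerate}
\end{definition}

Obviously, $\mathsf{B}(R)$ implies $\mathsf{DS}(R)$.
Over a fixed field $F$, some other statements of linear algebra are known to imply the axiom of choice in $\mathsf{ZF}$.
One is that every subspace has a complement (Bleicher~\cite{Bleicher1964}).
Another is that every spanning set contains a basis (Howard~\cite{Howard2007}, extending Halpern~\cite{Halpern1966} and Keremedis~\cite{Keremedis1996}).
The consequences drawn from $\mathsf{B}(F)$ itself have been much weaker.
For example, Morillon~\cite{Morillon2009} showed that $\mathsf{B}(\mathbb{F}_2)$ implies choice for families of pairs,
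and that $\mathsf{B}(\mathbb{Q})$ implies choice for families of linear orders isomorphic to $\mathbb{Z}$.
In the other direction, a basis of $\mathbb{R}$ over $\mathbb{Q}$ does not by itself yield a well-ordering of $\mathbb{R}$ (see~\cite{BSWY2018}).

Is there a field $F$ for which $\mathsf{B}(F)$ implies the axiom of choice? In particular, is $\mathbb{F}_2$, $\mathbb{Q}$ or $\mathbb{R}$ such a field?
This problem is discussed in~\cite{Morillon2009,HowardTachtsis2013}, and to our knowledge it has remained open for every field.
We show that every field has this property, and that $\mathsf{DS}$ can be used in place of $\mathsf{B}$.

\begin{theorem}\label{main}
The following is provable in $\mathsf{ZF}$. For every field $F$, each of $\mathsf{B}(F)$ and $\mathsf{DS}(F)$ is equivalent to the axiom of choice.
\end{theorem}

One step of the proof resembles a device from the work of Mao and Shen~\cite{MaoShen2025} on dual Dedekind finiteness.
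They arrange their atoms in levels tied together by an additive relation, make a change at one level,
and absorb it at all higher levels in a spare coordinate that the objects under consideration cannot see.
In Lemma~\ref{anchors}, we record a vector level by level, so that changing the vector affects only boundedly many levels,
and we place each entry in a spare coordinate that the supports of the earlier records cannot see.
Finite supports with respect to a basis play a role similar to that of finite supports in a permutation model.
The diagonal choice of the spare coordinates is a choice-free form of an argument of Chase~\cite{Chase1960} on direct products of modules.
The idea of extracting finite subsets from linear combinations goes back to~\cite{Bleicher1964,Blass1984}.

\section{The main construction}
We work in $\mathsf{ZF}$ and rely on two standard results, both of which use the axiom of foundation.
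The first is H.~Rubin's theorem (see~\cite[Theorem~9.1]{Jech1973}):
if the power set of every ordinal can be well-ordered, then the axiom of choice holds.
The second concerns the class $\OD(p)$ of sets that are definable from a given set $p$ and finitely many ordinals (see~\cite{MyhillScott1971}).
This class and a well-ordering $<_p$ of it are both given by formulas with the single parameter $p$,
and every set that is definable from members of $\OD(p)$ belongs to $\OD(p)$.

Until the end of the proof of Lemma~\ref{key}, $R$ is a nonzero ring for which $\mathsf{DS}(R)$ holds, and all modules are $R$-modules.
We write $\fin(Y)$ for the set of finite subsets of $Y$. For a nonempty set $Y$, let $V_Y$ be the free module with basis $Y$.
For $v\in V_Y$, let $\supp(v)\in\fin(Y)$ be the set of elements of $Y$ whose coefficient in $v$ is nonzero,
and let $\varepsilon(v)\in R$ be the sum of the coefficients of $v$. Put
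\[
W_Y=\{v\in V_Y\mid\varepsilon(v)=0\}.
\]

A \emph{frame} for a module $M$ is a family $\langle u_b,c_b\rangle_{b\in B}$ of elements $u_b\in M$ and homomorphisms $c_b:M\to R$
such that, for every $v\in M$, the set
\[
B(v)=\{b\in B\mid c_b(v)\neq0\}
\]
is finite and $v=\sum_{b\in B(v)}c_b(v)u_b$. This is the notion that appears in the classical dual basis lemma.
Frames are useful here because they pass to direct summands, and so can be obtained for many modules at once.

\begin{lemma}\label{frames}
For every set $\mathcal{M}$ of modules, there is a function that assigns a frame to each $M\in\mathcal{M}$.
\end{lemma}
\begin{proof}
Let $N=\bigoplus_{M\in\mathcal{M}}M$, with the canonical inclusions $j_M:M\to N$ and projections $\pi_M:N\to M$.
By $\mathsf{DS}(R)$, there are a module $E$ with a basis $B$ and homomorphisms $i:N\to E$ and $q:E\to N$ such that $q\circ i$ is the identity.
For $b\in B$, let $b^\ast:E\to R$ be the $b$-th coordinate function. Assign to $M$ the family given by
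\[
u_b=\pi_M(q(b)),\qquad c_b=b^\ast\circ i\circ j_M.
\]
Applying $\pi_M\circ q$ to the expansion of $i(j_M(v))$ in the basis $B$ shows that this is a frame for $M$.
\end{proof}

In view of Rubin's theorem, our goal is the next statement.

\begin{lemma}\label{key}
For every infinite ordinal $\kappa$, $\mathscr{P}(\kappa)$ can be well-ordered.
\end{lemma}

We prepare its proof with one lemma on modules and one on definability.
A \emph{filtration} of $W_Y$ is a nondecreasing sequence $K=\langle K_\alpha\rangle_{\alpha<\delta}$ of submodules of $W_Y$,
where $\delta$ is a nonzero limit ordinal and $\bigcup_{\alpha<\delta}K_\alpha=W_Y$.
An \emph{anchor} for $(Y,K)$ is a pair $(\alpha,z)$ such that $\alpha<\delta$, $z\in V_Y/K_\alpha$, and $\varepsilon(v)=1$ for all $v\in z$.
Each pair $(Y,K)$ has an anchor, but we need to choose anchors for many pairs simultaneously.

\begin{lemma}\label{anchors}
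Let $\mathcal{C}$ be a set of pairs $(Y,K)$, where $Y$ is nonempty and $K$ is a filtration of $W_Y$.
Then there is a function that assigns an anchor to each member of $\mathcal{C}$.
\end{lemma}
\begin{proof}
Let $(Y,K)\in\mathcal{C}$, with $K=\langle K_\alpha\rangle_{\alpha<\delta}$, and write $V=V_Y$.
Let $\lambda$ be the least nonzero ordinal such that there is no surjection from $\delta\times V\times\omega$ onto $\lambda$.
It exists by Hartogs' theorem, applied to $\mathscr{P}(\delta\times V\times\omega)$.
Let $P$ be the module of all functions $f$ on $\delta\times\lambda$ such that
\begin{enumerate}
  \item $f(\alpha,\xi)\in V/K_\alpha$ for all $\alpha<\delta$ and $\xi<\lambda$,
  \item for each $\alpha<\delta$, there are only finitely many $\xi<\lambda$ with $f(\alpha,\xi)\neq0$.
\end{enumerate}
The module $P$ is determined by $(Y,K)$, so Lemma~\ref{frames} supplies frames for all these modules simultaneously.
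It therefore suffices to define an anchor explicitly from $(Y,K)$ and a frame $\langle u_b,c_b\rangle_{b\in B}$ for $P$.

We define the spare coordinates $\xi_\alpha<\lambda$, for $\alpha<\delta$, by recursion.
Suppose that $\alpha\leqslant\delta$ and that $\xi_\beta$ has been defined for all $\beta<\alpha$.
Let $h_\alpha:V\to P$ be the homomorphism given by
\[
h_\alpha(v)(\beta,\xi)=
\begin{cases}
v+K_\beta & \text{if $\beta<\alpha$ and $\xi=\xi_\beta$,}\\
0         & \text{otherwise.}
\end{cases}
\]
If $\alpha<\delta$, put
\[
B_\alpha=\bigcup\{B(h_\beta(v))\mid\beta\leqslant\alpha,\ v\in V\},
\]
and let $\xi_\alpha$ be the least ordinal below $\lambda$ such that
\begin{equation}\label{spare}
u_b(\alpha,\xi_\alpha)=0\quad\text{for all }b\in B_\alpha.
\end{equation}
To see that there is such an ordinal, note that for $\beta\leqslant\alpha$ and $v\in V$,
\[
Z(\beta,v)=\{\xi<\lambda\mid u_b(\alpha,\xi)\neq0\text{ for some }b\in B(h_\beta(v))\}
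\]
is a finite set of ordinals. Define a function from $\delta\times V\times\omega$ to $\lambda$ by sending $(\beta,v,n)$
to the $n$-th element of $Z(\beta,v)$ when this is defined, and to $0$ otherwise.
This function is not onto $\lambda$, so some $\xi<\lambda$ lies outside all the sets $Z(\beta,v)$, as required.

The sequence $\langle B_\alpha\rangle_{\alpha<\delta}$ is nondecreasing. Let $C$ be its union, and define a homomorphism $r:P\to P$ by
\[
r(f)=\sum_{b\in B(f)\setminus C}c_b(f)u_b.
\]
If $w\in W_Y$, then $w\in K_\alpha$ for some $\alpha<\delta$, and hence $w\in K_\beta$ whenever $\alpha\leqslant\beta<\delta$.
It follows that $h_\delta(w)=h_\alpha(w)$. Thus $B(h_\delta(w))\subseteq B_\alpha\subseteq C$, and so $r(h_\delta(w))=0$.
Consequently, the element
\[
f^\ast=r(h_\delta(v))
\]
is the same for all $v\in V$ with $\varepsilon(v)=1$. There is such a $v$ because $Y$ is nonempty.

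For any such $v$, we have
\[
h_\delta(v)-f^\ast=\sum_{b\in B(h_\delta(v))\cap C}c_b(h_\delta(v))u_b.
\]
The finite set $B(h_\delta(v))\cap C$ is contained in $B_\gamma$ for some $\gamma<\delta$.
By~\eqref{spare}, the right-hand side vanishes at $(\gamma,\xi_\gamma)$, and therefore $f^\ast(\gamma,\xi_\gamma)=v+K_\gamma$.
Hence there is an $\alpha<\delta$ for which $(\alpha,f^\ast(\alpha,\xi_\alpha))$ is an anchor.
We assign to $(Y,K)$ the anchor given by the least such $\alpha$.
This definition refers only to $f^\ast$ and $\langle\xi_\alpha\rangle_{\alpha<\delta}$, so it involves no choice of $v$.
\end{proof}

\begin{lemma}\label{split}
Let $\kappa$ be an ordinal, let $p$ be a set, and put
\[
Y=\mathscr{P}(\kappa)\setminus\OD(p),\qquad I=\fin(Y)\setminus\{\varnothing\}.
\]
\begin{enumerate}[label=\upshape(\arabic*)]
  \item No element of $I$ belongs to $\OD(p)$.
  \item If $D\in\OD(p)$ is a nonempty subset of $I$, then $\OD(p)$ contains a sequence $\langle D_n\rangle_{n\in\omega}$
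        such that $D_0=D$ and $D_{n+1}\subsetneq D_n$ for all $n\in\omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The lexicographic order is a linear order of $\mathscr{P}(\kappa)$ that is definable from $\kappa$.
If $a\in I$ belonged to $\OD(p)$, then so would its least element, which is impossible since $a\subseteq Y$.

(2) We first show that every nonempty $D\subseteq I$ in $\OD(p)$ has a nonempty proper subset in $\OD(p)$.
By (1), $D$ is not a singleton, so there are distinct $a,a'\in D$.
Take a finite $e\subseteq\kappa$ such that $x\mapsto x\cap e$ is injective on the finite set $a\cup a'$, and let $T=\{x\cap e\mid x\in a\}$.
Both $e$ and $T$ are definable from finitely many ordinals. Hence the set
\[
\bigl\{d\in D\bigm|\{x\cap e\mid x\in d\}=T\bigr\}
\]
belongs to $\OD(p)$. It contains $a$ but not $a'$.

Now put $D_0=D$, and let $D_{n+1}$ be the $<_p$-least nonempty proper subset of $D_n$ in $\OD(p)$.
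The resulting sequence is definable from $p$ and $D$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
Let $X=\mathscr{P}(\kappa)$, and let $\eta$ be the least ordinal that does not inject into $\mathscr{P}(\fin(X))$. Note that $\omega<\eta$.
By Lemmas~\ref{frames} and~\ref{anchors}, there are functions $\Phi$ and $\Psi$ such that, for every nonempty $Y\subseteq X$,
\begin{enumerate}
  \item $\Phi(Y)$ is a frame for $W_Y$,
  \item $\Psi(Y,K)$ is an anchor for $(Y,K)$ whenever $K$ is a filtration of $W_Y$ of length less than $\eta$.
\end{enumerate}
Let $p=(R,\Phi,\Psi)$, and call a set \emph{definable} if it belongs to $\OD(p)$.
We show that $X\subseteq\OD(p)$, so that $<_p$ well-orders $X$.

Suppose instead that $Y=X\setminus\OD(p)$ is nonempty. Put $I=\fin(Y)\setminus\{\varnothing\}$ and $W=W_Y$.
The sets $Y$, $I$ and $W$ are definable, and so is the frame $\Phi(Y)=\langle u_b,c_b\rangle_{b\in B}$.
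We group the terms of this frame by their supports. For $a\in I$, let $s_a:W\to W$ be the homomorphism given by
\[
s_a(w)=\sum_{\substack{b\in B(w)\\ \supp(u_b)=a}}c_b(w)u_b.
\]
The family $\langle s_a\rangle_{a\in I}$ is definable. For each $w\in W$, only finitely many of the vectors $s_a(w)$ are nonzero, and
\begin{equation}\label{sum}
w=\sum_{a\in I}s_a(w).
\end{equation}

Call a set $J\subseteq I$ \emph{good} if $J$ is definable and there is a definable function $t:Y\times J\to W$ such that
\begin{enumerate}[label=(\alph*)]
  \item for each $x\in Y$, there are only finitely many $a\in J$ with $t(x,a)\neq0$,
  \item $t(x,a)-t(y,a)=s_a(x-y)$ for all $x,y\in Y$ and $a\in J$.
\end{enumerate}
The empty set is good. The union of two good sets $J_0$ and $J_1$ is good:
if $t_0$ and $t_1$ are witnesses for them, use $t_0$ on $Y\times J_0$ and $t_1$ on $Y\times(J_1\setminus J_0)$.
We establish three further facts about good sets.

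\smallskip
\textsc{Claim~1}. \emph{The set $I$ is not good.}

Suppose that $t$ witnesses that $I$ is good. By (a), for each $x\in Y$ we may form
\[
v_x=x-\sum_{a\in I}t(x,a)\in V_Y.
\]
By (b) and~\eqref{sum}, for all $x,y\in Y$,
\[
v_x-v_y=(x-y)-\sum_{a\in I}s_a(x-y)=0.
\]
So the vectors $v_x$ have a common value $v$, which is definable.
Since $\varepsilon(v)=1\neq0$, the set $\supp(v)$ is a definable element of $I$. This contradicts Lemma~\ref{split}(1).

\smallskip
\textsc{Claim~2}. \emph{Let $\delta<\eta$ be a nonzero limit ordinal, and let $\langle J_\alpha\rangle_{\alpha<\delta}$
be a definable nondecreasing sequence of subsets of $I$ with union $J$. Then $J\setminus J_\alpha$ is good for some $\alpha<\delta$.}

For $\alpha<\delta$, let
\[
K_\alpha=\{w\in W\mid s_a(w)=0\text{ for all }a\in J\setminus J_\alpha\}.
\]
These submodules form a definable nondecreasing sequence $K$.
Given $w\in W$, the finitely many $a\in J$ with $s_a(w)\neq0$ all lie in a single $J_\alpha$, and then $w\in K_\alpha$.
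Thus $K$ is a filtration of $W$, and the anchor $(\alpha,z)=\Psi(Y,K)$ is definable.
For $x\in Y$ and $a\in J\setminus J_\alpha$, put
\[
t(x,a)=s_a(x-v),\quad\text{where }v\in z.
\]
Here $x-v\in W$, because $\varepsilon(x)=\varepsilon(v)=1$.
The value does not depend on $v$, because any two elements of $z$ differ by an element of $K_\alpha$, on which $s_a$ vanishes.
Hence $t$ is definable. Computing all of its values with the same $v\in z$, we see that it satisfies (a) and (b).

\smallskip
\textsc{Claim~3}. \emph{The union $U$ of all good sets is good.}

The collection of good sets is definable and is contained in $\OD(p)$.
Listing it in $<_p$-increasing order gives a definable injective sequence $\langle G_\beta\rangle_{\beta<\theta}$.
Since each $G_\beta$ is a subset of $\fin(X)$, we have $\theta<\eta$.
For $\alpha\leqslant\theta$, let $U_\alpha=\bigcup_{\beta<\alpha}G_\beta$. We show by induction that every $U_\alpha$ is good.
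The initial and successor steps hold because good sets are closed under finite unions.
If $\delta\leqslant\theta$ is a nonzero limit ordinal, then Claim~2, applied to $\langle U_\alpha\rangle_{\alpha<\delta}$,
gives an $\alpha<\delta$ such that $U_\delta\setminus U_\alpha$ is good.
By the induction hypothesis $U_\alpha$ is good, and therefore so is $U_\delta$.
In particular, $U=U_\theta$ is good.

\smallskip
By Claims~1 and~3, $D=I\setminus U$ is a nonempty definable subset of $I$.
By Lemma~\ref{split}(2), there is a definable strictly decreasing sequence $\langle D_n\rangle_{n\in\omega}$ with $D_0=D$.
Let $J_n=D\setminus D_n$ and $J=\bigcup_{n\in\omega}J_n$.
By Claim~2, there is an $n\in\omega$ such that $J\setminus J_n$ is good, and hence $J\setminus J_n\subseteq U$.
On the other hand,
\[
\varnothing\neq D_n\setminus D_{n+1}\subseteq J\setminus J_n\subseteq I\setminus U.
\]
This contradiction shows that $Y$ is empty.
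\end{proof}

The argument used neither commutativity nor division in $R$, so we obtain the result for arbitrary nonzero rings.

\begin{theorem}\label{rings}
If $\mathsf{DS}(R)$ holds for some nonzero ring $R$, then the axiom of choice holds.
\end{theorem}
\begin{proof}
The power set of a finite ordinal is finite, and the power set of an infinite ordinal can be well-ordered by Lemma~\ref{key}.
Rubin's theorem now gives the axiom of choice.
\end{proof}

For a field $F$, the axiom of choice implies $\mathsf{B}(F)$ by Zorn's lemma, $\mathsf{B}(F)$ implies $\mathsf{DS}(F)$,
and $\mathsf{DS}(F)$ implies the axiom of choice by Theorem~\ref{rings}. This proves Theorem~\ref{main}.

\end{document}
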